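\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem*{cor}{Corollary}

\theoremstyle{definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\heading}[1]{\vspace{1cm}\textbf{\large #1}\nopagebreak\vspace{.5cm}\nopagebreak}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[Heegaard Genus and Degree One Maps]{Heegaard Genus, Bridge Number\\ and Degree One Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Theorems of Schubert and Blair limit how far bridge number can fall
when a trivial tangle is replaced by a more complicated one. The
corresponding principle for closed 3-manifolds is the long-standing
conjecture that Heegaard genus satisfies
$$g(M)\geq g(N)$$
whenever there is a degree one map $M\rightarrow N$. We disprove this
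conjecture. A manifold of genus at most five maps with degree one onto
a manifold of genus six, and $g(N)-g(M)$ can be arbitrarily large with
both $M$ and $N$ hyperbolic. For knots, we show that bridge number is
monotone under degree one maps if and only if the meridional rank
conjecture holds.
\end{abstract}

\heading{Introduction}

By a theorem of Schubert \cite{Sch54}, the bridge number of a
connected sum is
$$\beta(K_1\# K_2)=\beta(K_1)+\beta(K_2)-1.$$
In particular, tying a knot into a strand never lowers bridge number.
A Conway product replaces a trivial tangle of two strands by another
tangle. Scharlemann and Tomova bounded the bridge number of certain
such products from above \cite{ST08}, and Blair obtained the lower
bound $\beta(K_1\ast_c K_2)\geq\beta(K_1)-1$ for the distinguished
factor $K_1$ \cite{Bl07}. Behind such lower bounds is the expectation
that substituting a complicated piece for a trivial one should not
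make the whole much simpler. This paper concerns the general form of
that expectation.

All 3-manifolds will be compact, connected and orientable, and closed
ones will be oriented. We write $g(N)$ for the Heegaard genus of $N$
and $r(N)$ for the rank of $\pi_1(N)$.

In the double branched cover, a Conway product replaces a solid torus
by the exterior of a knot. When that exterior can be pinched back onto
the solid torus, the result is a degree one map. Haken \cite{Ha66} and
Waldhausen \cite{Wa70} showed that every degree one map between closed
3-manifolds is homotopic to a pinch of this kind, with a handlebody in
place of the solid torus. The expectation thus becomes the following
old conjecture (see \cite{BW05,Li22}).
\begin{quote}
\emph{If $M$ and $N$ are closed 3-manifolds and there is a degree one
map $M\rightarrow N$, then $g(M)\geq g(N)$.}
\end{quote}
The case $M=S^3$ is the Poincar\'e conjecture. Boileau and Wang
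studied the question for small manifolds \cite{BW05}. Li proved the
inequality for maps that pinch the exterior of a knot in a homology
sphere onto a solid torus \cite{Li22}.

A degree one map is surjective on fundamental groups, so
$g(M)\geq r(N)$. A counterexample must therefore have $r(N)<g(N)$.
Boileau and Zieschang found Seifert manifolds with this property
\cite{BZ84}, and Li found hyperbolic ones \cite{Li13}. A small
generating set, however, directly provides only a map of degree zero,
from a connected sum of copies of $S^1\times S^2$. Our main result is
that the degree can be made one.

\begin{thmA}\textbf{(Main Theorem)} There are a constant $\epsilon>0$
and degree one maps $M_n\rightarrow N_n$ between closed hyperbolic
3-manifolds such that $g(N_n)\rightarrow\infty$ and
$$g(M_n)\leq(1-\epsilon)\,g(N_n).$$
There is also a closed 3-manifold of genus six in which surgery on a
single null-homotopic knot yields a manifold of genus at most five,
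and the latter maps onto the former with degree one.
\end{thmA}

We know of no earlier counterexample. The theorem comes from a general
inequality, which involves a variant of the width of Scharlemann and
Thompson \cite{ST94}.

\begin{defn}
Consider a handle decomposition of a closed 3-manifold $N$ with one
0-handle and one 3-handle, the 1-handles and 2-handles being attached
one at a time in any order. Its \textbf{levels} are the surfaces
between consecutive handles. The \textbf{width} $w(N)$ is the least
$w$ for which there is such a decomposition whose levels are all
connected and of genus at most $w$.
\end{defn}

Clearly $w(N)\leq g(N)$. Stacking decompositions gives
$$w(N_1\# N_2)\leq\max\{w(N_1),w(N_2)\}.$$

\begin{thmB}
Every closed 3-manifold $N$ is the target of a degree one map from a
closed 3-manifold $M$ with
$$g(M)\leq r(N)+w(N).$$
If $N\neq S^3$, there is a hyperbolic such $M$ with
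$g(M)\leq r(N)+w(N)+1$.
\end{thmB}

Thus, for manifolds of bounded width, the bound $g(M)\geq r(N)$ is
sharp up to an additive constant. We deduce that the best linear
inequality between $g(N)$ and $g(M)$ has the same slope as the best
linear inequality between genus and rank. This slope is at least
$3/2$. We do not determine whether it is finite.

The method also applies to knots, where the basic move is a Conway
product. Let $E(K)$ denote the exterior of $K$, and let $nK$ be the
connected sum of $n$ copies of $K$. Maps between exteriors are required
to take boundary to boundary.

\begin{defn}
The \textbf{meridional rank} $\mu(K)$ is the least number of meridians
that generate $\pi_1(E(K))$.
\end{defn}

The meridional rank conjecture of Cappell and Shaneson
\cite[Problem 1.11]{Ki97} asserts that $\mu(K)=\beta(K)$.

\begin{thmC}
For every knot $K$ and every $n\geq1$ there are a knot $L$ and a degree
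one map $E(L)\rightarrow E(nK)$ with
$$\beta(L)\leq n(\mu(K)-1)+1+\beta(K).$$
The inequality $\beta(L)\geq\beta(J)$ holds for all degree one maps
$E(L)\rightarrow E(J)$ between knot exteriors if and only if the
meridional rank conjecture holds for all knots.
\end{thmC}

All three theorems rest on one observation. If a thin level carries
the whole fundamental group of the target, then the handles on its two
sides can be made to cancel by a surgery that does not change the
degree. The device of sliding a handle over a surface that carries the
whole group is familiar from the stable classification of surjections
of surface groups; see \cite[Section 6]{DT06}.

\heading{Thin Levels}

This section contains the cancellation move and a way to make the
domain of a map hyperbolic at the cost of one handle. Throughout,
$f:M\rightarrow N$ is a map between closed 3-manifolds.

\begin{defn}
A connected surface in $M$ is \textbf{surjective} if $f$ maps its
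fundamental group onto $\pi_1(N)$.
\end{defn}

The first lemma is essentially due to Boileau and Wang \cite{BW96}.

\begin{lemma}\label{surgery}
Let $c\subset M$ be a link, each component of which has null-homotopic
image in $N$, and let $M'$ be obtained by Dehn surgery on $c$. There is
a map $M'\rightarrow N$ which has the same degree as $f$ and agrees
with $f$ outside any given neighborhood of $c$.
\end{lemma}

Proof: After a homotopy supported in the given neighborhood, $f$ is
constant on each component of a smaller tubular neighborhood of $c$.
Use the same constant values on the new solid tori. The degree can be
computed at a point different from these values, so it does not
change. $\square$

\medskip

Recall that cutting $M$ along a two-sided surface and regluing by a
Dehn twist about a curve $c$ in the surface is a Dehn surgery on $c$.

\begin{lemma}\label{cancel}
Let $\Sigma\subset M$ be a closed two-sided surface, and let
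$a,b\subset\Sigma$ be disjoint curves that bound disks on opposite
sides of $\Sigma$. Suppose $\Sigma-(a\cup b)$ is connected and
surjective. Then there is a simple closed curve $c\subset\Sigma$ such
that

1) $f(c)$ is null-homotopic, and

2) the image of $b$ under a Dehn twist about $c$ meets $a$ transversely
in one point.
\end{lemma}

Proof: Cut $\Sigma$ along $a$ and $b$, and collapse the four boundary
circles to points $a_\pm$, $b_\pm$. Call the resulting closed surface
$F$. The union of $\Sigma$ with the two disks is homotopy equivalent to
$F\cup e_a\cup e_b$, where $e_a$ is an edge from $a_-$ to $a_+$ and
$e_b$ is an edge from $b_-$ to $b_+$. So $f$ induces a map from this
complex to $N$, and $\pi_1(F)$ maps onto $\pi_1(N)$.

Choose disjoint arcs in $F$, $c_1$ from $a_+$ to $b_-$ and $c_2$ from
$b_+$ to $a_-$. Let $\gamma$ be a loop in $F$ based at $b_-$ and missing
the other three points. Push $b_-$ around $\gamma$ by an isotopy of $F$
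which fixes those three points. This carries $c_1$ and $c_2$ to
disjoint embedded arcs which are homotopic in $F$, relative to their
endpoints, to $c_1\gamma$ and $c_2$. The new arcs join up in $\Sigma$
to form a simple closed curve $c$ that crosses each of $a$ and $b$
once and represents the loop
$$e_a\,c_1\,\gamma\,e_b\,c_2.$$
The image of $\gamma$ in $\pi_1(N)$ is arbitrary, so we can choose
$\gamma$ to make the image of this loop trivial. This gives 1).

Since $c$ crosses $b$ once, twisting $b$ about $c$ inserts one copy of
$c$ into $b$. That copy crosses $a$ once, and $b$ misses $a$. This
gives 2). $\square$

\medskip

The \textbf{distance} of a Heegaard splitting $V\cup_\Sigma W$ is the
distance in the curve complex of $\Sigma$ between the sets $\D_V$ and
$\D_W$ of meridians of $V$ and $W$. A manifold with a splitting of
distance at least three contains no essential sphere, disk, annulus or
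torus \cite{He01,Sc06}. If it is closed, then it is not Seifert fibered
\cite{He01}, so by geometrization it is hyperbolic.

The next proof follows the method of Kobayashi \cite{Ko88} and Hempel
\cite{He01}. The extra point is to use only twists about null-homotopic
curves. See \cite{FLP} for the facts about measured laminations.

\begin{lemma}\label{distance}
Let $Z$ be a closed 3-manifold with a Heegaard splitting of genus
$g\geq1$. There is a degree one map $Z'\rightarrow Z$, where $Z'$ has a
Heegaard splitting of genus $g+1$ and distance at least three.
\end{lemma}

Proof: Stabilize once to get $Z=V\cup_\Sigma W$, with meridians $a$ of
$V$ and $b$ of $W$ meeting in one point. Let $\Gamma$ be the group
generated by the Dehn twists about those curves in $\Sigma$ that are
null-homotopic in $Z$. Regluing by an element of $\Gamma$ is surgery
on a link of such curves, placed on parallel copies of $\Sigma$. By
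Lemma \ref{surgery}, it suffices to find $\phi\in\Gamma$ with
$d(\D_V,\phi(\D_W))\geq3$.

\textbf{Claim:} There is $T\in\Gamma$ with the following property. For
every filling measured lamination $\lambda$ and all large $k$, the
projective class of $T^k(\lambda)$ is not in the closure of $\D_V$.

Since $b$ crosses a meridian of $V$ once, we can write $V=P\times I$,
where $P$ is a regular neighborhood of a planar trivalent graph and $b$
is a component of $\partial P=\partial P\times\{1/2\}$. The disks dual
to the edges of the graph cut $\Sigma$ into pairs of pants. Let $U$ be
the set of measured laminations whose intersection numbers with the
three cuffs of each pair of pants satisfy the strict triangle
inequalities. This is an open cone. A weighted multicurve lies in $U$
exactly when, in each pair of pants, it has arcs joining all three
pairs of distinct cuffs. This condition does not depend on the choice
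of positive weights, and $\partial P$ satisfies it. No meridian of $V$
satisfies it: a meridian either misses all the cuffs or, by an
outermost arc argument, contains an essential arc in some pair of pants
from one cuff to itself.

Let $\delta$ be a curve that crosses $b$ once, and let $c$ be the
boundary of a regular neighborhood of $b\cup\delta$. After applying a
high power of a pseudo-Anosov map of $\Sigma-b$, we may assume that $c$
meets every component of $\partial P-b$ essentially. Let $R$ be the
product of the right Dehn twists about those components. The curve
$R^j(c)$ misses $b$. It represents a commutator of $b$ and
$R^j(\delta)$, so it is null-homotopic in $Z$. As $j\rightarrow\infty$,
the laminations $\frac1jR^j(c)+b$ converge to $\partial P$ with positive
weights. Hence, for some $j$, the curve $c'=R^j(c)$ satisfies
$c'\cup b\in U$.

Let $T$ be the product of the right Dehn twists about $c'$ and $b$. If
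$\lambda$ is filling, then $\frac1kT^k(\lambda)$ converges to
$i(\lambda,c')c'+i(\lambda,b)b$, which lies in $U$. This proves the
claim.

In the same way, using $a$, we find $T'\in\Gamma$ with the
corresponding property for $\D_W$. There are two meridians of $V$ that
fill $\Sigma$, so Thurston's construction gives a pseudo-Anosov
$\psi\in\Gamma$. Let $\lambda^+$ and $\lambda^-$ be its attracting and
repelling laminations. Fix $k$ so large that $\lambda^+$ is not in the
closure of $\mathcal A=T^{-k}(\D_V)$ and $\lambda^-$ is not in the
closure of $\mathcal B=T'^{-k}(\D_W)$.

Suppose that for every $n$ there are $x_n\in\mathcal A$,
$y_n\in\mathcal B$ and a curve $z_n$ disjoint from both $x_n$ and
$\psi^n(y_n)$. The $y_n$ stay away from $\lambda^-$, so $\psi^n(y_n)$
converges projectively to $\lambda^+$. As $\lambda^+$ is filling and
uniquely ergodic, $z_n$ converges to $\lambda^+$, and then so does
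$x_n$. This contradicts the choice of $k$. Thus
$d(\mathcal A,\psi^n(\mathcal B))\geq3$ for some $n$, and we take
$\phi=T^k\psi^nT'^{-k}$. $\square$

\heading{Inequalities}

\begin{thmB}
Every closed 3-manifold $N$ is the target of a degree one map from a
manifold of genus at most $r(N)+w(N)$. If $N\neq S^3$, it is also the
target of a degree one map from a hyperbolic manifold of genus at most
$r(N)+w(N)+1$.
\end{thmB}

Proof: Put $r=r(N)$ and $w=w(N)$. Consider degree one maps
$f:M\rightarrow N$ together with a construction of $M$ that starts from
a handlebody, attaches 1-handles and 2-handles one at a time, and ends
by attaching a handlebody. Call the construction \emph{admissible} if
every level, including the boundaries of the two handlebodies, is
connected, surjective and of genus at most $r+w$.

First we produce an admissible construction. Let $Q$ be the connected
sum of $r$ copies of $S^1\times S^2$, and write
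$Q=H\cup(S\times I)\cup H'$, where $H$ and $H'$ are handlebodies of
genus $r$. There is a map from $Q$ to $N$, factoring through a wedge of
$r$ circles, which is surjective on $\pi_1$. Combined with the identity
of $N$, it gives a degree one map
$$N\# Q\rightarrow N\vee Q\rightarrow N.$$
Take a handle decomposition of $N$ realizing $w$, and form the
connected sum along the following balls. In $N$, use the union of the
0-handle, the 3-handle and a neighborhood of an arc between them that
meets each level once and misses the other handles. In $Q$, use
$D\times I$ for a disk $D\subset S$. Then $N\# Q$ is obtained from $H$
by attaching the 1-handles and 2-handles of $N$ in their original
order, followed by $H'$. Each level is the connected sum of $S$ with a
level of $N$. It contains a copy of $S-D$, so it is surjective.

Now choose $M$, $f$ and an admissible construction with as few handles
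as possible. Suppose some 2-handle is immediately followed by a
1-handle. Let $F_-$, $F$ and $F_+$ be the levels before, between and
after these two handles. Move the feet of the 1-handle off the 2-handle
and attach the 1-handle first. The new intermediate level $\Sigma$
contains the belt circle $a$ of the 1-handle and the attaching circle
$b$ of the 2-handle. They are disjoint and bound disks on opposite
sides. Moreover, $\Sigma-(a\cup b)$ is a copy of $F$ with four disks
removed, so it is connected and surjective.

Let $c$ be the curve given by Lemma \ref{cancel}, and reglue along
$\Sigma$ by a Dehn twist about $c$. By Lemma \ref{surgery}, the new
manifold has a degree one map to $N$ that agrees with $f$ outside the
region between $F_-$ and $F_+$. The 2-handle now crosses the belt
circle of the 1-handle once, so this region has become a product. We
have an admissible construction with two fewer handles, a
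contradiction.

Hence all the 1-handles precede all the 2-handles. The level between
them is a Heegaard surface for $M$ of genus at most $r+w$. The second
statement follows by applying Lemma \ref{distance} to $M$ and
composing the two maps. $\square$

\begin{cor}
For a real number $\kappa\geq1$, the following are equivalent.

1) There is a constant $C$ such that $g(N)\leq\kappa\,g(M)+C$ for every
degree one map $M\rightarrow N$ between closed 3-manifolds.

2) $g(N)\leq\kappa\,r(N)$ for every closed 3-manifold $N$.
\end{cor}

Proof: Since $r(N)\leq g(M)$, 2) implies 1). Assume 1). The connected
sum of $n$ copies of $N$ has rank at most $n\,r(N)$ and width at most
$g(N)$. Its genus is $n\,g(N)$, because genus is additive \cite{Ha68}.
By Theorem B,
$$n\,g(N)\leq\kappa\,\bigl(n\,r(N)+g(N)\bigr)+C.$$
Divide by $n$ and let $n\rightarrow\infty$. $\square$

\medskip

To obtain hyperbolic targets, we need hyperbolic manifolds of bounded
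width whose genus greatly exceeds their rank. We build them from two
results of Li. The first is the main construction of \cite{Li13}, from
which the closed examples of that paper are obtained by filling. The
second is the genus formula of \cite{Li10}, which holds for all
sufficiently complicated gluing maps.

\medskip

\textbf{(L1)} There is an irreducible, atoroidal 3-manifold $X$, with
connected incompressible boundary of genus $h\geq2$, such that
$r(X)<g(X)$.

\medskip

\textbf{(L2)} Let $X_1$ and $X_2$ be irreducible 3-manifolds whose
boundaries are connected and have the same genus $h\geq2$. There is a
homeomorphism $\partial X_1\rightarrow\partial X_2$ for which
$g(X_1\cup X_2)=g(X_1)+g(X_2)-h$.

\begin{lemma}\label{chain}
Let $X$ be as in (L1). There is a constant $w$ such that, for every
$n\geq2$, there is a closed hyperbolic 3-manifold $N_n$ with
$$g(N_n)\geq10n\,g(X),\qquad r(N_n)\leq n\,(10g(X)-1),\qquad
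w(N_n)\leq w.$$
\end{lemma}

Proof: Put $m=10h+4$. Apply Lemma \ref{distance} to the connected sum
of $m$ copies of $S^1\times S^2$. We get a closed manifold
$Z'=V\cup W$ with $b_1(Z')\geq m$, whose splitting has genus $m+1$ and
distance at least three. Write $V$ as a boundary connected sum of ten
handlebodies of genus $h$, two handlebodies of genus two and a solid
torus. Shrink the first twelve summands into the interior of $V$. Call
the ten of genus $h$ the \emph{side} handlebodies, and the other two
the \emph{left} and \emph{right} handlebodies.

Take $n$ copies of $Z'$. For each $i<n$, remove the right handlebody
from copy $i$ and the left handlebody from copy $i+1$, and identify the
two new boundary components. Call the resulting closed manifold
$N^{(0)}$. Removing a handlebody does not lower $b_1$, and gluing along
a surface of genus two lowers the total by at most four. Therefore
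$$g(N^{(0)})\geq b_1(N^{(0)})\geq nm-4(n-1)\geq10nh.$$

We now replace the $10n$ side handlebodies by copies of $X$, one at a
time. Suppose $N^{(j)}$ has been constructed, and let $P$ be the result
of removing the next side handlebody from it. A Heegaard surface for
$P$ is also one for $N^{(j)}$, so $g(P)\geq g(N^{(j)})$. Write
$P=P'\# P''$, with $P'$ irreducible and $P''$ closed. Glue $X$ to $P'$
as in (L2), and put $N^{(j+1)}=P\cup X$. By additivity of genus,
\begin{align*}
g(N^{(j+1)})&=g(P'')+g(P')+g(X)-h\\
&\geq g(N^{(j)})+g(X)-h.
\end{align*}
Thus $N_n=N^{(10n)}$ has genus at least $10n\,g(X)$.

The manifold $N_n$ is a chain of blocks $B_1,\dots,B_n$ glued along
surfaces of genus two. Each $B_i$ consists of ten copies of $X$ and a
manifold $Y_i$, obtained from $Z'$ by removing eleven or twelve
handlebodies. It remains to check the other three properties.

\textbf{Rank.} Since $W$ is a handlebody, $\pi_1(B_i)$ is a quotient of
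$\pi_1(B_i-\mathrm{int}\,W)$. The latter is the free product of ten
copies of $\pi_1(X)$, two groups of rank at most four and an infinite
cyclic group. Hence
$$r(N_n)\leq n\,(10r(X)+9)\leq n\,(10g(X)-1).$$

\textbf{Width.} The $Y_i$ are of three types: first, middle and last.
For each type, fix a Heegaard splitting with the right boundary
component, if there is one, on one side and all other boundary
components on the other side. Amalgamate it with ten copies of a fixed
splitting of $X$. This gives a splitting of $B_i$ separating its left
boundary from its right boundary. Its genus is bounded by a constant
$w$ that depends neither on $n$ nor on the gluing maps. The negative
boundary of each of its compression bodies is connected or empty.
Stacking these splittings therefore gives a handle decomposition of
$N_n$ whose levels are connected and of genus at most $w$.

\textbf{Hyperbolicity.} The Heegaard surface of $Z'$ is a Heegaard
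surface for $Y_i$, and drilling creates no new meridians, so its
distance is still at least three. Thus $Y_i$ contains no essential
sphere, disk, annulus or torus. It follows that $N_n$ is irreducible
and that all the gluing surfaces are incompressible. An incompressible
torus meeting them minimally would either lie in one piece or meet some
$Y_i$ in an essential annulus, and both are impossible. If $N_n$ were
Seifert fibered, the gluing surfaces would be horizontal and $Y_i$
would be an $I$-bundle. So $N_n$ is hyperbolic by Thurston's theorem
for Haken manifolds. $\square$

\begin{thmA}
There are $\epsilon>0$ and degree one maps $M_n\rightarrow N_n$ between
closed hyperbolic 3-manifolds with $g(N_n)\rightarrow\infty$ and
$g(M_n)\leq(1-\epsilon)\,g(N_n)$.
\end{thmA}

Proof: Take $N_n$ from Lemma \ref{chain}. Theorem B gives a hyperbolic
$M_n$ and a degree one map $M_n\rightarrow N_n$ with
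$$g(M_n)\leq r(N_n)+w+1\leq
\Bigl(1-\frac{1}{10g(X)}\Bigr)g(N_n)+w+1.$$
Put $\epsilon=1/(20g(X))$ and discard finitely many terms. $\square$

\medskip

The remaining assertion of Theorem A is proved in Example 1.

\heading{Conway Products}

We now carry out the same cancellation for bridge spheres. Fix an
oriented knot $J\subset S^3$ and a height function on $S^3$ whose
regular levels are spheres.

\begin{defn}
A \textbf{$J$-map} for an oriented link $L$ is a map
$f:S^3\rightarrow S^3$ that takes $E(L)$ to $E(J)$ and takes a tubular
neighborhood of $L$ to one of $J$ by a map of oriented disk bundles. An
arc $\tau$ meeting $L$ only in its endpoints is \textbf{flat} if the
path $f(\tau\cap E(L))$ is homotopic in $E(J)$, relative to its
endpoints, into $\partial E(J)$.
\end{defn}

A $J$-map restricts to a map $E(L)\rightarrow E(J)$ of the same degree.
A connected surface in $S^3-L$ is now called surjective if its
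fundamental group maps onto $\pi_1(E(J))$. A regular neighborhood
$\eta(\tau)$ meets $L$ in a trivial tangle, and replacing this tangle
is a generalized Conway product in the sense of \cite{Bl07}.

\begin{lemma}\label{conway}
Let $f$ be a $J$-map for $L$ and let $\tau$ be flat. Let $L'$ be
obtained by replacing $L\cap\eta(\tau)$ with any oriented tangle having
the same oriented endpoints. Then $L'$ has a $J$-map of the same
degree. Outside $\eta(\tau)$, it agrees with a map homotopic to $f$
through $J$-maps.
\end{lemma}

Proof: Every homotopy of $f|_L:L\rightarrow J$ extends to a homotopy
through $J$-maps. Use such a homotopy to send both arcs of
$L\cap\eta(\tau)$ to one point of $J$, and let $\Delta$ be the meridian
disk at that point. By sliding the image of one of the arcs around $J$,
we can also arrange that $f(\tau\cap E(L))$ is homotopic into
$\partial\Delta$. The ball $\eta(\tau)$ deformation retracts to the
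union of $\tau$ and the tubular neighborhoods of the two arcs. So after
a further homotopy, $f$ takes $\eta(\tau)$ into $\Delta$ and
$\eta(\tau)\cap E(L)$ into $\partial\Delta$.

On the four-holed sphere $\partial\eta(\tau)\cap E(L)$, the map to the
circle $\partial\Delta$ represents the cohomology class with value one
on each oriented meridian. This class extends over the exterior of the
new tangle, with value one on each of its meridians. Hence $f$ extends
from $\partial\eta(\tau)$ to a map $\eta(\tau)\rightarrow\Delta$, giving
a $J$-map for $L'$. The old and new maps differ only on a ball that both
send into a disk, so their degrees agree. $\square$

\medskip

A \textbf{shadow} in a level sphere $\Sigma$ is the arc in which
$\Sigma$ meets a bridge disk for a maximum or minimum of $L$.

\begin{lemma}\label{flat}
Let $\alpha\subset\Sigma$ be a shadow with an endpoint $p$. Let
$\alpha'$ be disjoint from $\alpha$, and be either a shadow with an
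endpoint $q$ or a single point $q\in L\cap\Sigma$. Suppose
$\Sigma-(L\cup\alpha\cup\alpha')$ is surjective. Then there is a flat
arc in $\Sigma$ from $p$ to $q$ whose interior misses
$L\cup\alpha\cup\alpha'$.
\end{lemma}

Proof: Start with any such arc, not necessarily flat. Push a small disk
containing $\alpha$ around a loop $\gamma$ that misses $\alpha'$ and the
other points of $L\cap\Sigma$. The boundary of this disk is
null-homotopic in $E(L)$. As in Lemma \ref{cancel}, the effect on the
homotopy class of the arc in $E(L)$ is therefore to insert $\gamma$.
The image of $\gamma$ in $\pi_1(E(J))$ is arbitrary, so we can make the
arc flat. $\square$

\begin{thmC}
For every knot $K$ and every $n\geq1$ there are a knot $L$ and a degree
one map $E(L)\rightarrow E(nK)$ with
$\beta(L)\leq n(\mu(K)-1)+1+\beta(K)$. Bridge number is monotone under
degree one maps of knot exteriors if and only if $\mu=\beta$ for all
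knots.
\end{thmC}

Proof: Put $J=nK$ and $m=n(\mu(K)-1)+1$. The summands share a meridian,
so $\pi_1(E(J))$ is generated by $m$ meridians. By stacking bridge
positions of $K$, place $J$ so that every level sphere meets it in at
most $2\beta(K)$ points. Beside $J$, on the other side of a vertical
plane, place an unlink $O$ of $m$ components. Give each component one
minimum, lying below $J$, and one maximum, lying above $J$.

There is a degree one $J$-map for $J\cup O$ that takes the meridians of
$O$ to the chosen generators. To construct it, homotope the identity to
be constant on a ball containing $O$. Then redefine it on disjoint
balls around the components of $O$, sending each into the union of a
meridian disk of $J$ and a path from that disk to the base point.

The levels above all the minima of $O$ and below all its maxima now
have two properties: they are surjective, and they meet the link in at
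most $2(m+\beta(K))$ points. We modify the link within this range of
levels, keeping both properties and a degree one $J$-map.

Suppose a maximum is immediately followed, as height increases, by a
minimum. Let $F$ be a level between them. Lower the minimum past the
maximum. In the new intermediate level $\Sigma$ the two have disjoint
shadows $\alpha$ and $\alpha'$. The complement of the link and these
shadows in $\Sigma$ is a copy of the punctured sphere $F$ with two
disks removed, so it is surjective. Choose endpoints $p$ of $\alpha$
and $q$ of $\alpha'$ at which the link crosses $\Sigma$ in the same
direction, and join them by the flat arc of Lemma \ref{flat}. Insert a
half twist along this arc, as Lemma \ref{conway} allows. The two
shadows now meet in exactly one point, a common endpoint, so the
maximum and the minimum cancel. The remaining levels keep both
properties. Repeating this, we reach a link in bridge position with at
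most $m+\beta(K)$ bridges.

This link may have several components. The lowest minimum of $J$ was
never cancelled, so the level just below the highest minimum is
surjective. Let $\alpha$ be a shadow of the highest minimum in a bridge
sphere, and let $p$ be an endpoint of $\alpha$. If some component does
not contain $p$, choose a point $q$ where it crosses the sphere in the
same direction as at $p$. Insert a half twist along a flat arc from $p$
to $q$. This merges two components and adds no critical points. Repeat
in a level just below the twist until the link is a knot $L$. This
proves the first statement.

Suppose $\mu(K)<\beta(K)$. By Schubert's formula,
$\beta(nK)=n(\beta(K)-1)+1$, and this exceeds $\beta(L)$ as soon as
$n>\beta(K)$. So monotonicity fails.

Conversely, suppose $\mu=\beta$ for all knots, and let
$E(L)\rightarrow E(J)$ have degree one, with $J$ nontrivial. The map is
homotopic to one that is a homeomorphism on the boundary. It then
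extends to a degree one map from $S^3$ to a Dehn filling of $E(J)$,
which must be simply connected. By Property P \cite{KM04}, the map takes
meridians to meridians. Since it is surjective on $\pi_1$, we have
$\beta(L)\geq\mu(L)\geq\mu(J)=\beta(J)$. $\square$

\heading{Examples}

\textbf{Example 1}

Here we complete the proof of Theorem A. Let $N_0$ be the Seifert
manifold over $S^2$ with exceptional fibers of orders $2,2,2,3$ and
Euler number $\pm7/6$ whose fundamental group is
$$G=\langle x_1,x_2,x_3\mid x_1^2=x_2^2=x_3^2=(x_1x_2x_3)^3\rangle.$$
Boileau and Zieschang proved that a Seifert manifold over $S^2$ with
exceptional fibers of these orders has genus three when its Euler
number is not $\pm1/6$ \cite{BZ84}. Thus $g(N_0)=3$. A splitting
$V\cup W$ of this genus is obtained by taking $V$ to be a neighborhood
of the three fibers of order two, joined by two horizontal arcs. The
group $\pi_1(V)$ is free on $x_1,x_2,x_3$.

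We recall their observation that $G$ has two generators, in the form we
need. Put $z=x_1x_2x_3$, and let $t=x_i^2=z^3$, which is central. Let
$$u=x_1^5x_2=x_1x_2t^2,\qquad v=x_1x_3.$$
Using $x_i^{-1}=x_it^{-1}$, we find
$$uv^{-1}u^{-1}v=x_1x_2x_3^{-1}x_1^{-1}x_2^{-1}x_3=z^2t^{-3}=z^{-7}.$$
Since $z^7=zt^2$, we have $u^{-1}z^7=x_3$. So the subgroup generated by
$u$ and $v$ contains $x_3$, then $x_1=vx_3^{-1}$, and then
$x_2=x_1^{-5}u$. It is all of $G$.

The elements $x_1,u,v$ form a basis of the free group $\pi_1(V)$, and
every basis can be realized by handle slides. Hence $V$ contains a
nonseparating disk $D$ such that $\pi_1(V-D)=\langle u,v\rangle$. It
follows that $\pi_1(\partial V-\partial D)$ maps onto $G$.

Let $N=N_0\# N_0$, so that $g(N)=6$. Form the connected sum $\Sigma$ of
the two Heegaard surfaces in such a way that the two copies of $V$ lie
on opposite sides. Let $a$ and $b$ be the two copies of $\partial D$.
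They are disjoint and bound disks on opposite sides. The surface
$\Sigma-(a\cup b)$ is connected and carries all of $\pi_1(N)=G\ast G$.

Lemma \ref{cancel}, applied to the identity of $N$, gives a
null-homotopic knot $c\subset\Sigma$. Let $M$ be obtained by regluing
along $\Sigma$ with a Dehn twist about $c$. In $M$, the genus six
splitting has meridians on opposite sides that cross once, so it is
stabilized. By Lemma \ref{surgery}, there is a degree one map
$M\rightarrow N$, and
$$g(M)\leq5<6=g(N).$$
This counterexample uses only Lemmas \ref{surgery} and \ref{cancel},
the genus of $N_0$ and the additivity of genus. In particular, it is
independent of (L1) and (L2).

\vspace{.5cm}

\textbf{Example 2}

Let $N$ be the connected sum of $n$ copies of $N_0$. Its genus is $3n$,
its rank is $2n$ and its width is at most three. Every manifold that
maps onto $N$ with degree one has genus at least $2n$. By Theorem B,
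there is one of genus at most $2n+3$, and a hyperbolic one of genus at
most $2n+4$. Consequently no inequality $g(N)\leq\kappa\,g(M)+C$ with
$\kappa<3/2$ holds for all degree one maps, even when the domain is
required to be hyperbolic.

\begin{thebibliography}{99}

\bibitem{Bl07} R. Blair, \emph{Bridge number and Conway products},
arXiv:0712.1625.

\bibitem{BW96} M. Boileau and S. Wang, \emph{Non-zero degree maps and
surface bundles over $S^1$}, J. Differential Geom. 43 (1996).

\bibitem{BW05} M. Boileau and S. Wang, \emph{Degree one maps between
small 3-manifolds and Heegaard genus}, Algebr. Geom. Topol. 5 (2005).

\bibitem{BZ84} M. Boileau and H. Zieschang, \emph{Heegaard genus of
closed orientable Seifert 3-manifolds}, Invent. Math. 76 (1984).

\bibitem{DT06} N. Dunfield and W. Thurston, \emph{Finite covers of
random 3-manifolds}, Invent. Math. 166 (2006).

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux
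de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{Ha66} W. Haken, \emph{On homotopy 3-spheres}, Illinois J.
Math. 10 (1966).

\bibitem{Ha68} W. Haken, \emph{Some results on surfaces in
3-manifolds}, in Studies in Modern Topology, Math. Assoc. Amer., 1968.

\bibitem{He01} J. Hempel, \emph{3-manifolds as viewed from the curve
complex}, Topology 40 (2001).

\bibitem{Ki97} R. Kirby (ed.), \emph{Problems in low-dimensional
topology}, in Geometric Topology (Athens, GA, 1993), Amer. Math. Soc.,
1997.

\bibitem{Ko88} T. Kobayashi, \emph{Heights of simple loops and
pseudo-Anosov homeomorphisms}, Contemp. Math. 78 (1988).

\bibitem{KM04} P. Kronheimer and T. Mrowka, \emph{Witten's conjecture
and Property P}, Geom. Topol. 8 (2004).

\bibitem{Li10} T. Li, \emph{Heegaard surfaces and the distance of
amalgamation}, Geom. Topol. 14 (2010).

\bibitem{Li13} T. Li, \emph{Rank and genus of 3-manifolds}, J. Amer.
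Math. Soc. 26 (2013).

\bibitem{Li22} T. Li, \emph{Heegaard genus, degree-one maps, and
amalgamation of 3-manifolds}, J. Topol. 15 (2022).

\bibitem{Sc06} M. Scharlemann, \emph{Proximity in the curve complex:
boundary reduction and bicompressible surfaces}, Pacific J. Math. 228
(2006).

\bibitem{ST94} M. Scharlemann and A. Thompson, \emph{Thin position for
3-manifolds}, Contemp. Math. 164 (1994).

\bibitem{ST08} M. Scharlemann and M. Tomova, \emph{Conway products and
links with multiple bridge surfaces}, Michigan Math. J. 56 (2008).

\bibitem{Sch54} H. Schubert, \emph{\"Uber eine numerische
Knoteninvariante}, Math. Z. 61 (1954).

\bibitem{Wa70} F. Waldhausen, \emph{On mappings of handlebodies and of
Heegaard splittings}, in Topology of Manifolds (Athens, GA, 1969),
Markham, 1970.

\end{thebibliography}

\end{document}
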